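\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\En}{\mathcal E}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title[Attractors and mixing up to the energy-critical power]{Global Attractors and Mixing for the Periodic Non-linear Schr\"odinger Equation up to the Energy-Critical Power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the forced and weakly damped defocusing quintic Schr\"odinger equation on $\T^3$, which is energy-critical, has a global attractor in $H^1$. The attractor has finite box dimension and is exactly two derivatives smoother than the force. Nothing is assumed small, and the result also covers the cubic equation on $\T^3$, all odd powers on $\T$ and $\T^2$, and lower order terms of either sign. For a pure power the attractor is a single equilibrium, whereas one linear term can make its dimension arbitrarily large. For pure powers and a generic smooth force, we also show that bounded noise acting on the constant Fourier mode alone produces exponential mixing.
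\end{abstract}
\maketitle

\section{Introduction}

Our subject is the long time behavior of solutions to
\begin{equation}\tag{fdNLS}\label{eq}
\begin{cases}
iu_t+\Delta u-g(|u|^2)u+i\gamma u=f(x),\\
u(0)=u_0\in H^1(\T^d),
\end{cases}
\end{equation}
where $\T=\R/2\pi\mathbb Z$, $\gamma>0$, and $g$ is a real monic polynomial of degree $m\ge1$. The leading term is $|u|^{p-1}u$ with $p=2m+1$, and its scaling exponent is
\[
s_c=\frac d2-\frac2{p-1}.
\]
Throughout the paper,
\begin{equation}\label{range}
d\in\{1,2\}\ \text{ and $p\ge3$ is odd},\qquad\text{or}\qquad d=3\ \text{ and }\ p\in\{3,5\}.
\end{equation}
The case of main interest is $(d,p)=(3,5)$, where $s_c=1$. There the equation without force or damping is globally well-posed by a theorem of Ionescu and Pausader \cite{IP}, which builds on \cite{CKSTT,HTT}.

The damping acts equally on all frequencies and regularizes nothing in finite time. Nevertheless, on the circle Ghidaglia \cite{Gh} found a finite dimensional weak attractor, Wang \cite{Wa} showed that it attracts in norm, and Goubet \cite{Go1} proved that it is smooth. Molinet \cite{Mo} treated the cubic equation in $L^2(\T)$. In two dimensions, Goubet \cite{Go2} obtained asymptotic smoothing on $\T^2$ under a growth restriction on the non-linearity, and Komech and Kopylova \cite{KK} constructed attractors in the energy space. An energy-critical theory is available for the damped wave equation \cite{KSZ}, which has a Lyapunov function. We know of no counterpart for \eqref{eq}.

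Our starting point is the paper of McConnell \cite{Mc}. For $d=1$ and odd $p\ge5$ he proved that a solution differs from a phase rotation of the linear evolution by a smoother function. For $g(\rho)=\rho^m$ and $f\in H^1$ he deduced the existence of an attractor that is compact in $H^s$ for $s<\frac{3p+1}{2(p-1)}$. That smoothing relies on the resonance structure of the circle. When $d\ge2$, a fast wave traveling in the $x_2$ direction feels the whole of a potential $V(t,x_1)$, and not only its mean. We replace it by a weaker property, Lemma \ref{LY}, which survives in higher dimensions and at the critical power.

\begin{theorem}\label{T1}
Assume \eqref{range}, and let $\gamma>0$ and $f\in L^2(\T^d)$. Then \eqref{eq} is globally well-posed in $H^1$ and has a global attractor $\A$, that is, a compact invariant set that attracts every bounded subset of $H^1$. Moreover:
\begin{itemize}
\item[a)] If $f\in H^\sigma$, $\sigma\ge0$, then $\A-(\Delta+i\gamma)^{-1}f$ is bounded in $H^{\sigma+4}$, so $\A$ is compact in $H^{\sigma+2}$. Conversely, if one point of $\A$ lies in $H^{\sigma+2}$, then $f\in H^\sigma$.
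\item[b)] $\A$ has finite box dimension in $H^1$.
\item[c)] For each $0<\kappa<\gamma$ there is a compact set $\mathcal M\supset\A$ of finite box dimension such that $\dist_{H^1}(u(n),\mathcal M)\le C(R)e^{-\kappa n}$ for $n\in\mathbb N$ and $\|u_0\|_{H^1}\le R$.
\end{itemize}
\end{theorem}

The size of the attractor depends on the lower order terms.

\begin{theorem}\label{T2}
Assume \eqref{range}.
\begin{itemize}
\item[a)] If $g(\rho)=\rho^m$, then for all $\gamma>0$ and $f\in L^2$ the attractor is one equilibrium $u_*$, and $\|u(t)-u_*\|_{H^1}\le C(R)e^{-\gamma t/(p+1)}$ when $\|u_0\|_{H^1}\le R$.
\item[b)] If $g(\rho)=\rho^m-\alpha$ with $\alpha>0$, then for a suitable constant $f$,
\[
\dim\A\ge\#\Big\{\xi\in\mathbb Z^d:\ |\xi|^4+\gamma^2<\big(\tfrac{m\alpha}{m+1}\big)^2\Big\}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
Part a) identifies the attractor of \cite{Mc}: it is a point. The proof is an elementary convexity argument, which we have not found in the literature.
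\end{remark}

We next replace $f$ by $f+\eta(t,x)$, with $\eta$ random. On an interval, Debussche and Odasso \cite{DO} proved ergodicity for white noise acting on sufficiently many modes. On the circle, Chen, Xiang and Zhang \cite{CXZ} recently used non-linear smoothing to prove exponential mixing for bounded degenerate noise.

We use the Haar noise of \cite{KNS}. Let $E\subset C^\infty(\T^d)$ be a finite dimensional complex space containing the constants, with real basis $e_1,\dots,e_D$. Let $(h_n)_{n\ge0}$ be the Haar system on $[0,1]$ with $\|h_n\|_\infty=1$. On the intervals $[k,k+1)$ the noise consists of independent copies of
\begin{equation}\label{noise}
\eta(t)=\sum_{n\ge0}\sum_{l=1}^Db_n\xi_{nl}h_n(t)e_l,\qquad b_n>0,\qquad\sum_{j\ge0}\max_{2^j\le n<2^{j+1}}b_n<\infty.
\end{equation}
The $\xi_{nl}$ are independent, with a common even density $\varrho\in C^1(\R)$ that is supported in $[-1,1]$ and positive at $0$. The non-degeneracy condition is:
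\begin{itemize}
\item[(N)] Finitely many of the functions $\Delta^ka$, with $k\ge0$ and $a\in E\cup\{f\}$, are the components of a smooth embedding of $\T^d$.
\end{itemize}

\begin{theorem}\label{T3}
Assume \eqref{range} and {\rm(N)}, with $f\in C^\infty$ and $\gamma>0$. The Markov chain $(u(n))_{n\ge0}$ on $H^1$ has a finite, non-zero number of ergodic stationary measures, all carried by a bounded subset of $C^\infty$. If $g(\rho)=\rho^m$, there is exactly one, $\mu$, and there is $c>0$ such that
\[\Big|\mathbb E\,\phi(u(n))-\int\phi\,d\mu\Big|\le C(R)e^{-cn}\big(\|\phi\|_\infty+\Lip\phi\big)
\]
for $\|u_0\|_{H^1}\le R$ and every bounded Lipschitz function $\phi:H^1\to\R$.
\end{theorem}

\begin{remark}
The amplitude of the noise is arbitrary. If $E$ is spanned by $1,e^{ix_1},\dots,e^{ix_d}$, then (N) holds for every $f$. If $E=\C$, so that the noise is constant in space, then (N) holds for an open dense set of $f\in C^\infty$. Indeed, embeddings form an open set, and any trigonometric polynomial satisfies (N) after adding $\epsilon\sum_{j\le d}(e^{i(N+2j)x_j}+e^{i(N+2j+1)x_j})$ with $N$ large.
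\end{remark}

\begin{remark}
The bound of \cite{IP} is not quantitative, so in the critical case neither are our constants. This is also why we use bounded rather than white noise. We say nothing about data below the energy space.
\end{remark}

Several tools are borrowed. Compactness comes from Ball's energy method \cite{Ba,Wa}, used at critical growth as in \cite{KSZ}. Time dependent quadratic forms for the linearized flow appear in \cite{Gh}. Passing from an estimate like Lemma \ref{LY} to regularity in time and to finite dimension is the quasi-stability method of \cite{CL}; see also \cite{EMZ,HR}. The mixing argument combines the gradient estimates of Hairer and Mattingly \cite{HM} with the use of the jumps of the noise in \cite{KNS}.

Section \ref{S2} contains the Cauchy theory and the substitute for smoothing. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S3}, and Theorem \ref{T3} in Section \ref{S4}.

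\section{Smoothing for Differences}\label{S2}

\subsection{Background}
All spaces are regarded as real, with pairing $\langle a,b\rangle=\operatorname{Re}\int a\bar b\,dx$. We write $\|\cdot\|_s$ for the $H^s$ norm, with $\|w\|_1^2=\|\nabla w\|_0^2+\|w\|_0^2$, and $P_N$ for the Littlewood--Paley projections. Let
\[
G(\rho)=\int_0^\rho g,\qquad H(z)=\tfrac12G(|z|^2),\qquad F(z)=\nabla H(z)=g(|z|^2)z,
\]
where $\C$ is identified with $\R^2$. We treat the deterministic and random problems together by studying
\begin{equation}\label{eqeta}
iu_t+\Delta u+i\gamma u=F(u)+f+\eta,\qquad\eta\in L^\infty_tE.
\end{equation}
Constants may depend on $g,\gamma,f,E$ and on a bound for $\eta$.

Put $q=4$ if $d=3$ and $q=2p$ if $d\le2$. Then $q\ge p-1$, with equality only in the critical case. Define
\[
\X(I)=C(I;H^1)\cap L^q(I;C(\T^d)),\qquad\X=\X([0,1]).
\]
Smooth functions of $(t,x)$ are dense in $\X$. A \emph{solution} is a distributional solution that lies in $\X(I)$ for each compact interval $I$ of its lifespan.

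We quote two results from the dispersive theory.
\begin{itemize}
\item[(S)] For $r>2(d+2)/d$ one has
\[
\|e^{it\Delta}P_N\varphi\|_{L^r([0,1]\times\T^d)}\lesssim N^{\frac d2-\frac{d+2}r}\|P_N\varphi\|_0,
\]
see \cite{KV1}. By transference, the same bound holds for $P_Nu$ with the atomic norm $\|P_Nu\|_{X^0}$ of \cite{HTT} on the right. These norms satisfy $\sum_NN^2\|P_Nu\|_{X^0}^2\lesssim\|u\|_{X^1}^2$ and $\|u\|_{L^\infty H^1}\lesssim\|u\|_{X^1}$.
\item[(IP)] For each $R$ there are $\tau_0,\Lambda>0$ such that, if $\|U_0\|_{H^1(\T^3)}\le R$, the solution $U\in C_tH^1$ of $iU_t+\Delta U=|U|^4U$ with datum $U_0$ satisfies $\|U\|_{X^1([0,\tau_0])}\le\Lambda$. This is the uniform space-time bound of \cite[\S6]{IP}, together with the stability theory of \cite[\S3]{IP}.
\end{itemize}

The atomic spaces are needed only in the next lemma. The summation in its proof is familiar from $\R^3$, see \cite{KV2}.

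\begin{lemma}\label{Str}
Let $I=[0,\tau]$ with $\tau\le1$. If $iw_t+\Delta w=\mathcal G$, then
\begin{equation}\label{str}
\|w\|_{\X(I)}\lesssim\|w(0)\|_1+\|\mathcal G\|_{L^1(I;H^1)}.
\end{equation}
The solution in {\rm(IP)} satisfies $\|U\|_{\X([0,\tau_0])}\lesssim\Lambda$. Finally, for $1\le k\le p$,
\begin{equation}\label{prod}
\|u_1\cdots u_k\|_{L^1(I;H^1)}\lesssim\tau^{1-\frac{k-1}q}\sum_j\|u_j\|_{L^\infty H^1}\prod_{i\ne j}\|u_i\|_{L^qL^\infty}.
\end{equation}
\end{lemma}

\begin{proof}
Estimate \eqref{prod} follows from the product rule and H\"older's inequality. By Minkowski's inequality, it suffices to prove \eqref{str} for $\mathcal G=0$. For $d=1$ this is Sobolev embedding. For $d=2$, (S) and Bernstein's inequality give $\|P_Nw\|_{L^qL^\infty}\lesssim N^{-2/q}\|w(0)\|_1$, which is summable.

Let $d=3$, and let $w$ be a free solution or the function $U$. The same two inequalities give
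\[
\|P_Nw\|_{L^rL^\infty}\lesssim N^{\frac12-\frac2r}c_N,\qquad r>\tfrac{10}3,
\]
where $\|c_N\|_{\ell^2}\lesssim\|w(0)\|_1$ or $\|c_N\|_{\ell^2}\lesssim\Lambda$, respectively. Expand the fourth power of $\sum_N\|P_Nw(t)\|_\infty$, order the frequencies, and use H\"older's inequality in time with reciprocal exponents $\frac9{40},\frac14,\frac14,\frac{11}{40}$. We obtain
\[
\int\Big(\sum_N\|P_Nw(t)\|_\infty\Big)^4dt\lesssim\sum_{N_1\le\dots\le N_4}\Big(\frac{N_1}{N_4}\Big)^{1/20}c_{N_1}c_{N_2}c_{N_3}c_{N_4}\lesssim\sum_Nc_N^4.\qedhere
\]
\end{proof}

For $u,v\in\X$ set
\[
L_{u,v}=\int_0^1F'(v+\lambda(u-v))\,d\lambda,\qquad\text{so that}\qquad F(u)-F(v)=L_{u,v}(u-v).
\]
At each point $(t,x)$ this is a real \emph{symmetric} $2\times2$ matrix.

\begin{lemma}\label{Lin}
Let $|I|\le1$, $\gamma\ge0$, and $\|u\|_{\X(I)},\|v\|_{\X(I)}\le A$. The Cauchy problem for
\begin{equation}\label{lin}
iw_t+\Delta w+i\gamma w=L_{u,v}w+\mathcal G
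\end{equation}
has a unique solution in $\X(I)$, and $\|w\|_{\X(I)}\le C(A)(\|w(0)\|_1+\|\mathcal G\|_{L^1H^1})$.
\end{lemma}

\begin{proof}
Divide $I$ into $C(A,\epsilon)$ intervals of length at most $\epsilon$, on each of which $u$ and $v$ have $L^qL^\infty$ norm at most $\epsilon$. Every monomial of $L_{u,v}w-i\gamma w$ is a constant multiple of $w$, or has at least two factors taken from $u,v$ and their conjugates. So each term on the right of \eqref{prod} contains a factor $\epsilon$. For small $\epsilon$, \eqref{str} gives a contraction on each interval.
\end{proof}

\subsection{Global Well-posedness}
Define
\[
\En(u)=\tfrac12\|\nabla u\|_0^2+\int H(u)\,dx+\langle f,u\rangle,\qquad\En'(u)=-\Delta u+F(u)+f.
\]
Since $H^1\subset L^{p+1}$, the functional $\En$ is bounded on bounded subsets of $H^1$. Also $\En(u)\ge c\|u\|_1^2-C$. Equation \eqref{eqeta} reads $u_t=-i\En'(u)-\gamma u-i\eta$.

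\begin{lemma}\label{GWP}
For $u_0\in H^1$, equation \eqref{eqeta} has a unique solution on $[0,\infty)$. It satisfies
\begin{equation}\label{absorb}
\En(u(t))\le e^{-2\gamma t}\En(u_0)+C,\qquad\|u\|_{\X([t,t+1])}\le C(\|u(t)\|_1).
\end{equation}
The map $(u_0,\eta)\mapsto u$ is smooth from $H^1\times L^\infty(0,1;E)$ to $\X$, and each of its derivatives is bounded on bounded sets.
\end{lemma}

\begin{proof}
Uniqueness follows from Gronwall's inequality in $L^2$, because $L_{u,v}\in L^1L^\infty$.

Let $\psi(t)=-i\int_0^te^{i(t-s)\Delta}f\,ds$. The corresponding Fourier multiplier is bounded by $\min(t,2|\xi|^{-2})$, so $\|\psi(t)\|_2\lesssim1$ and $\|\psi(t)\|_1\lesssim t^{1/2}$ for $t\le1$. Since $H^2\subset C(\T^d)$, we get $\|\psi\|_{\X([0,\tau])}\lesssim\tau^{1/q}$.

Suppose $\|u_0\|_1\le R$. If $q>p-1$, Lemma \ref{Str} gives a contraction for $u-\psi$ on an interval $[0,\tau(R)]$. In the critical case we perturb the pure quintic equation, as is done on $\R^d$ in \cite{TVZ}. Take $U$ from (IP) with datum $u_0$ and write $u=U+\psi+w$. Then $w(0)=0$ and
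\[
iw_t+\Delta w-L^0w=F(u)-|U|^4U-L^0w-i\gamma u+\eta=:\mathcal N(w),
\]
where $L^0$ is the derivative of $|z|^4z$ at $U$. Each quintic monomial in $\mathcal N$ contains $\psi$ or at least two copies of $w$. All other monomials have degree at most three. By \eqref{prod}, on the ball $\|w\|_{\X([0,\tau])}\le r\le1$ the map $\mathcal N$ into $L^1H^1$ has size $O_R(\tau^{1/4}+r^2)$ and Lipschitz constant $O_R(\tau^{1/4}+r)$. Lemma \ref{Lin} for $L^0$ gives a contraction if $r$ and then $\tau$ are small in terms of $R$.

For any solution, $F(u)\in L^1_{\rm loc}H^1$ and $u_t\in L^\infty_{\rm loc}H^{-1}$. Mollifying in $x$ therefore justifies
\begin{equation}\label{en0}
\frac d{dt}\En(u)=-\gamma\langle\En'(u),u\rangle-\langle\En'(u),i\eta\rangle.
\end{equation}
With $\Phi(\rho)=\rho g(\rho)-G(\rho)$, this becomes
\begin{equation}\label{en}
\frac d{dt}\En(u)+2\gamma\En(u)=-\gamma\int\Phi(|u|^2)\,dx+\gamma\langle f,u\rangle+\langle u,i\Delta\eta\rangle-\langle F(u)+f,i\eta\rangle.
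\end{equation}
The leading term of $\Phi$ is $\frac m{m+1}\rho^{m+1}$. Hence the right side is at most
\[
-c\|u\|_{L^{p+1}}^{p+1}+C(1+\|u\|_{L^{p+1}}^p)\le C.
\]
This proves global existence and \eqref{absorb}. Finally, the Duhamel equation is polynomial on $\X$, and its linearization is invertible by Lemma \ref{Lin}. The implicit function theorem gives the last assertion.
\end{proof}

Note that a distributional solution in $L^\infty H^1\cap L^qL^\infty$ automatically belongs to $\X$, by Lemma \ref{Str} applied to $u-\psi$. We write $S(u_0,\eta)=u(1)$.

\subsection{The Main Estimate}
We do not show that the linearized flow is close to the free one. Instead we show that it contracts the $H^1$ norm almost as much as the damped free flow does, up to a term of lower order.

\begin{lemma}\label{LY}
Let $\mathcal U\subset\X$ be compact and let $\theta>e^{-\gamma}$. There is $C$ such that, for all $u,v\in\mathcal U$, every solution of \eqref{lin} satisfies
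\begin{equation}\label{ly}
\|w(1)\|_1\le\theta\|w(0)\|_1+C\|w(0)\|_0+C\|\mathcal G\|_{L^1H^1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $0<\delta<1$, and cover $\mathcal U$ by finitely many balls of radius $\delta$ with smooth centers. Let $\tilde u,\tilde v$ be centers within $\delta$ of $u,v$, and put $\tilde L=L_{\tilde u,\tilde v}$. Let $\tilde w$ solve
\[
\tilde w_t=-i(-\Delta+\tilde L)\tilde w-\gamma\tilde w,\qquad\tilde w(0)=w(0).
\]
By \eqref{prod} and Lemma \ref{Lin},
\begin{equation}\label{pert}
\|w-\tilde w\|_\X\le C_0\big(\delta\|w(0)\|_1+\|\mathcal G\|_{L^1H^1}\big),
\end{equation}
where $C_0$ does not depend on $\delta$.

The matrices $\tilde L$ and $\tilde L_t$ are bounded by a constant $C_\delta$. In particular $\|\tilde w(t)\|_0\le C_\delta\|w(0)\|_0$ on $[0,1]$. Since $\tilde L$ is symmetric, the quantity $Q=\|\nabla\tilde w\|_0^2+\langle\tilde L\tilde w,\tilde w\rangle$ satisfies
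\[
Q'=-2\gamma Q+\langle\tilde L_t\tilde w,\tilde w\rangle.
\]
Integrating gives $\|\tilde w(1)\|_1^2\le e^{-2\gamma}\|w(0)\|_1^2+C_\delta\|w(0)\|_0^2$. Now use \eqref{pert} with $C_0\delta\le\theta-e^{-\gamma}$.
\end{proof}

\section{Global Attractors}\label{S3}

Fix a compact set $\K\subset L^\infty(0,1;E)$. Call $\eta$ \emph{admissible} if $\eta(n+\cdot)\in\K$ for every integer $n$. The deterministic problem is the case $\K=\{0\}$. A \emph{complete trajectory} is a solution on $\R$, with an admissible $\eta$, that is bounded in $H^1$. Let $\A$ be the set of values at time $0$ of complete trajectories. By \eqref{absorb} these trajectories are uniformly bounded. Also $S(\A\times\K)=\A$.

\subsection{Reductions and Lemmas}

\begin{lemma}\label{Comp}
The set $\A$ is non-empty and compact in $H^1$. As $n\to\infty$, $\dist(u(n),\A)\to0$ uniformly for bounded data and admissible $\eta$. If $\K=\{0\}$, the same holds along real times.
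\end{lemma}

\begin{proof}
Let $u_j$ solve \eqref{eqeta} on $[-n_j,\infty)$ with admissible $\eta_j$, where $n_j\to\infty$ and $u_j(-n_j)$ is bounded in $H^1$. The $n_j$ need not be integers when $\K=\{0\}$. All the assertions follow once we show that a subsequence of $u_j(0)$ converges in $H^1$ to a point of $\A$.

By \eqref{absorb}, the $u_j$ are bounded in $\X(I)$ uniformly over unit intervals $I$, and $\partial_tu_j$ is bounded in $L^\infty H^{-1}$. Passing to a subsequence, we may assume that $\eta_j\to\eta$ in $L^\infty_{\rm loc}E$, that $u_j\to u$ in $C_{\rm loc}L^p$, and that $u_j(t)\rightharpoonup u(t)$ in $H^1$ for every $t$. The limit is a distributional solution in $L^\infty H^1\cap L^q_{\rm loc}L^\infty$, hence a complete trajectory.

Multiply \eqref{en} for $u_j$ by $e^{2\gamma t}$ and integrate over $[-T,0]$. As $\Phi$ is bounded below, Fatou's lemma applies to the first term on the right. The other terms converge. Comparing with the same identity for $u$, we find
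\[
\limsup_j\En(u_j(0))\le\En(u(0))+Ce^{-2\gamma T}.
\]
Let $T\to\infty$ and apply Fatou's lemma to $\int H(u_j(0))$. This gives $\limsup_j\|\nabla u_j(0)\|_0\le\|\nabla u(0)\|_0$, so $u_j(0)\to u(0)$ in $H^1$.
\end{proof}

For $\delta>0$, let $Y_\delta$ be the set of $u_0$ such that $\dist(u(n),\A)\le\delta$ for all integers $n\ge0$ and all admissible $\eta$. This set is closed, contains $\A$, and satisfies $S(Y_\delta\times\K)\subset Y_\delta$. By Lemma \ref{Comp}, every bounded set enters $Y_\delta$ after a number of steps that does not depend on $\eta$.

\begin{lemma}\label{Reg}
Let $\mathcal D=\{\partial_t\}$ if $\K=\{0\}$, or let $\mathcal D=\{\partial_{x_1},\dots,\partial_{x_d}\}$ if $f\in C^\infty$. For every product $\partial^\beta$ of elements of $\mathcal D$,
\[
\|\partial^\beta u\|_{\X([n,n+1])}\le C_\beta
\]
for all complete trajectories $u$ and all $n\in\mathbb Z$.
\end{lemma}

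\begin{proof}
The case $\beta=0$ is \eqref{absorb}. Assume the bound up to order $k$, and take $|\beta|=k$ and $\partial\in\mathcal D$. For $0<h<1$, let $u^h$ be the translate of $u$ by $h$ in the direction of $\partial$, and put $\delta_hu=(u^h-u)/h$. Then $w=\partial^\beta\delta_hu$ solves \eqref{lin} with coefficient $L_{u^h,u}$ and source
\[
\mathcal G=\partial^\beta\delta_h(f+\eta)+\sum_{\beta'<\beta}\binom\beta{\beta'}\big(\partial^{\beta-\beta'}L_{u^h,u}\big)\partial^{\beta'}\delta_hu.
\]
The first term vanishes if $\partial=\partial_t$. Each $\partial^{\beta'}\delta_hu$ is an average of translates of a derivative of order at most $k$. So, by \eqref{prod} and the induction hypothesis, $\mathcal G$ is bounded in $L^1H^1$ on unit intervals, uniformly in $h$.

Next, $\|w(t)\|_{-1}\le C$. For a spatial derivative this is immediate. For the time derivative it follows from the equation for $\partial_t^ku$, since a product of at most $p$ functions of $H^1$ lies in $H^{-1}$.

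The restrictions of $u(n+\cdot)$ and $u^h(n+\cdot)$ to $[0,1]$ belong to one compact subset of $\X$, namely the set of spatial translates of solutions with $(u_0,\eta)\in\A\times\K$. Apply Lemma \ref{LY} with $\theta<1$, together with $\|w\|_0^2\le\|w\|_1\|w\|_{-1}$. The finite quantity $M_h=\sup_n\|w(n)\|_1$ then satisfies
\[
M_h\le\theta M_h+CM_h^{1/2}+C.
\]
Thus $M_h\le C$, and Lemma \ref{Lin} bounds $w$ in $\X([n,n+1])$. Letting $h\to0$ bounds $\partial\partial^\beta u$ in $L^\infty H^1\cap L^qL^\infty$ on unit intervals. Its equation and Lemma \ref{Str} place it in $\X([n,n+1])$.
\end{proof}

\subsection{Proofs of Theorems \ref{T1} and \ref{T2}}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $\K=\{0\}$. Lemmas \ref{GWP} and \ref{Comp} give global well-posedness and the attractor.

\textbf{Part a).} By Lemma \ref{Reg}, both $\partial_t^ku$ and $\partial_t^{k+1}u$ are bounded in $L^qL^\infty$ on unit intervals. Hence each $\partial_t^ku$ is bounded in $L^\infty_{t,x}$. Write the equation as
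\begin{equation}\label{ell}
u-(\Delta+i\gamma)^{-1}f=(\Delta+i\gamma)^{-1}\big(F(u)-iu_t\big).
\end{equation}
This identity and its time derivatives show that every $\partial_t^ku$ is bounded in $H^2$.

For $r\ge2$ the space $H^r$ is an algebra. If every $\partial_t^ku$ is bounded in $H^r$, the same identities therefore bound all of them in $H^{\min(r,\sigma)+2}$. After finitely many steps we reach $r=\sigma+2$, and then the right side of \eqref{ell} is bounded in $H^{\sigma+4}$. Rellich's theorem gives compactness.

Conversely, suppose a point of $\A$ lies in $H^{\sigma+2}$. By what we just proved, $f\in H^{\sigma'}$ implies $f\in H^{\min(\sigma,\sigma'+2)}$. Iterate from $\sigma'=0$.

\textbf{Parts b) and c).} Fix $e^{-\gamma}<\theta_0<\theta_1<\theta=e^{-\kappa}$. Lemma \ref{LY} gives $\|DS(u)w\|_1\le\theta_0\|w\|_1+C\|w\|_0$ for $u\in\A$. Since $DS$ is Lipschitz on bounded sets, the same holds with $\theta_1$ within distance $4\delta$ of $\A$, if $\delta$ is small. Integrating along a segment,
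\begin{equation}\label{qs}
\|S(u)-S(v)\|_1\le\theta_1\|u-v\|_1+C\|u-v\|_0
\end{equation}
whenever $u,v\in Y_\delta$ and $\|u-v\|_1\le3\delta$.

By Rellich's theorem there is $K\ge2$, independent of $r$, such that any set of $H^1$ diameter at most $r$ splits into $K$ pieces of $L^2$ diameter at most $(\theta-\theta_1)r/C$. If the set lies in $Y_\delta$ and $r\le3\delta$, the image of each piece has $H^1$ diameter at most $\theta r$, by \eqref{qs}. Now $Y_\delta$ is a union of finitely many, say $K_0$, sets of diameter at most $3\delta$. Therefore $S^nY_\delta$ is a union of at most $K_0K^n$ non-empty sets of diameter at most $3\delta\theta^n$.

Pick one point from each of these sets to form $V_n$, and let $\mathcal M$ be the closure of $\bigcup_nV_n$. Then $S^nY_\delta$ lies within $3\delta\theta^n$ of $\mathcal M$. This gives the rate of attraction. Since $\A\subset S^nY_\delta$, it also gives $\A\subset\mathcal M$. Finally, $V_k\subset S^nY_\delta$ for $k\ge n$, so $\mathcal M$ is covered by $2K_0K^n$ sets of diameter at most $3\delta\theta^n$. Thus $\mathcal M$ is compact, with box dimension at most $\kappa^{-1}\log K$.
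\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
\textbf{Part a).} Here $\En$ is convex. The operator $u\mapsto\En'(u)-i\gamma u$ from $H^1$ to $H^{-1}$ is continuous, monotone and coercive, because $\langle iu,u\rangle=0$. By the Browder--Minty theorem there is $u_*\in H^1$ with $\En'(u_*)=i\gamma u_*$. Consider the relative energy
\[
\mathcal B(u)=\En(u)-\En(u_*)-\langle i\gamma u_*,u-u_*\rangle.
\]
Uniform convexity of $|z|^{p+1}$ gives
\[
\mathcal B(u)\ge\tfrac12\|\nabla(u-u_*)\|_0^2+c\|u-u_*\|_{L^{p+1}}^{p+1}.
\]
Along a solution, \eqref{en0} yields
\begin{align*}
\frac d{dt}\mathcal B(u)&=-\gamma\langle\En'(u),u\rangle-\langle i\gamma u_*,-i\En'(u)-\gamma u\rangle\\
&=-\gamma\langle\En'(u)-i\gamma u_*,u-u_*\rangle\le-\gamma\mathcal B(u).
\end{align*}
The last step uses $\langle\En'(u),u-u_*\rangle\ge\En(u)-\En(u_*)$. Hence $\mathcal B(u(t))\le e^{-\gamma t}\mathcal B(u_0)$, which proves the decay and shows that $\A=\{u_*\}$.

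\textbf{Part b).} Choose $a>0$ with $a^{2m}=\alpha/(m+1)$, and set $f=(i\gamma-g(a^2))a$. The constant $a$ is an equilibrium. With $b=m\alpha/(m+1)$, the linearized equation is
\[
iw_t+\Delta w+i\gamma w=b\bar w.
\]
On each real eigenfunction of $-\Delta$ with eigenvalue $|\xi|^2$, this is a $2\times2$ system with eigenvalues $-\gamma\pm(b^2-|\xi|^4)^{1/2}$. These systems are uniformly diagonalizable for large $\xi$. So the part of the spectrum of $DS(a)$ outside the unit disc has the multiplicity stated in the theorem. The corresponding local strong unstable manifold of the smooth map $S$ has that dimension. Its points have bounded backward orbits, so it lies in $\A$.
\end{proof}

\section{Mixing}\label{S4}

Assume the hypotheses of Theorem \ref{T3}. Let $\K$ be the set of all series \eqref{noise} with $|\xi_{nl}|\le1$, which is compact in $L^\infty(0,1;E)$. By Lemma \ref{Reg}, $\A$ is bounded in $C^\infty$, and solutions starting on $\A$ are bounded in every $H^k$. Write $P\phi(u)=\mathbb E\,\phi(S(u,\eta))$ and $\osc\phi=\sup\phi-\inf\phi$. We identify $E$ with $\R^D$.

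\subsection{Propagation of the Noise}
The first lemma is a form of the observability property of \cite{KNS}.

\begin{lemma}\label{Jump}
Almost every $\eta$ has the following property. If $a\in C([0,1];\R^D)$ and $a\cdot\eta$ agrees almost everywhere with a continuous function, then $a=0$.
\end{lemma}

\begin{proof}
Being a uniform limit of step functions, $\eta$ has one-sided limits. Let $J_Q$ be its jump at the midpoint of a dyadic interval $Q$. This jump involves only Haar functions supported in $Q$, so disjoint intervals give independent jumps. The coordinates of $J_Q$ are independent, identically distributed, symmetric and without atoms.

Fix $a_0\ne0$. With probability at least $2^{-D}/D$, the coordinates of $J_Q$ have the same signs as those of $a_0$, and the largest coordinates of both vectors, in modulus, occur at the same index. In that event
\begin{equation}\label{goodjump}
a_0\cdot J_Q\ge|a_0||J_Q|/D>0.
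\end{equation}
Hence, almost surely, for every rational $a_0\ne0$ the midpoints satisfying \eqref{goodjump} are dense.

If $a\cdot\eta$ agrees with a continuous function, then $a\cdot J_Q=0$ at the midpoint of every $Q$. If $a\ne0$, there is a rational $a_0$ with $|a-a_0|<|a_0|/D$ on some interval. This contradicts \eqref{goodjump}.
\end{proof}

\begin{lemma}\label{Dense}
Let $u_0\in\A$, and let $\eta\in\K$ be as in Lemma \ref{Jump}. Then the vectors $\partial_{\xi_{nl}}S(u_0,\eta)$ span a dense subspace of $H^1$.
\end{lemma}

\begin{proof}
Let $\varphi_1\in H^{-1}$ annihilate these vectors. Write the equation as $u_t=X(u)-i\eta$, where
\[
X(u)=X_0(u)-iF(u),\qquad X_0(u)=i\Delta u-\gamma u-if.
\]
Let $\varphi\in C([0,1];H^{-1})$ solve $\varphi_t=-DX(u)^*\varphi$ with $\varphi(1)=\varphi_1$. The coefficients of this linear equation are smooth in $x$. By duality,
\[
0=\langle\varphi_1,\partial_{\xi_{nl}}S\rangle=b_n\int_0^1h_n(t)\langle\varphi(t),-ie_l\rangle\,dt.
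\]
The Haar system is complete, so $\varphi(t)$ annihilates $E$ for every $t$.

\textbf{Step 1: brackets.} Consider vector fields $Z(u)$ that are polynomials in $u$, $\bar u$ and their spatial derivatives, with smooth coefficients. Set $[Y,Z]=DZ\cdot Y-DY\cdot Z$. Then
\[
\frac d{dt}\langle\varphi,Z(u)\rangle=\langle\varphi,[X,Z](u)\rangle+\sum_l\eta_l(t)\langle\varphi,[-ie_l,Z](u)\rangle,
\]
and all the pairings are continuous in $t$. If $\langle\varphi,Z(u)\rangle\equiv0$, Lemma \ref{Jump} shows that the pairings in the sum vanish identically, and then so does the first one on the right.

It follows that $\langle\varphi,Z(u)\rangle\equiv0$ for every $Z$ in the smallest real vector space $\mathcal I$ that contains $E$ and is invariant under brackets with $X$ and with $E$. By the Jacobi identity, $\mathcal I$ is an ideal in the Lie algebra generated by $X$ and $E$. In particular, it is a Lie algebra.

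\textbf{Step 2: pointwise Hamiltonian fields.} For a real polynomial $h$ on $\C=\R^2$, put $Z_h(u)=-i\nabla h(u)$, and let $\mathfrak h=\{h:Z_h\in\mathcal I\}$. This space is closed under Poisson brackets. It contains the affine functions, since $\C\subset E$, and so it is closed under partial derivatives. For $e\in\C$ we have $[e,X]=Z_{\partial_eH}-\gamma e$. Thus $\mathfrak h$ contains every derivative of $H$ of positive order.

The leading term of $H$ is a multiple of $z^{m+1}\bar z^{m+1}$. Its derivatives of order $p-1$ span the quadratic forms, and those of order $p-2\ge1$ include a non-zero cubic form. The lower order terms of $H$ contribute only affine functions to these derivatives.

Under the Poisson bracket, the quadratic forms make up $\mathfrak{sl}_2(\R)$, which acts irreducibly on the forms of each degree. So $\mathfrak h$ contains all cubic forms. Writing $z=y_1+iy_2$, we have $\{y_1^3,y_2^k\}=3ky_1^2y_2^{k-1}$. By induction on the degree, $\mathfrak h$ contains every polynomial. In particular $Z_H\in\mathcal I$, and $\mathcal I$ is invariant under brackets with $X_0=X-Z_H$.

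\textbf{Step 3: constant fields.} Let $\mathcal C\subset C^\infty(\T^d)$ be the space of fields in $\mathcal I$ that do not depend on $u$. Brackets with $Z_h$, for quadratic $h$, show that $\mathcal C$ is invariant under the pointwise action of traceless real $2\times2$ matrices. These generate the full matrix algebra, so $\mathcal C=\mathcal C_\R+i\mathcal C_\R$ for a space $\mathcal C_\R$ of real functions. For $a,b\in\mathcal C_\R$,
\[
[a,[b,Z_{y_1^3}]]=-6iab,\qquad[a,X_0]=i\Delta a-\gamma a,\qquad[Z_{-|z|^2/2},X_0]=-f.
\]
Hence $\mathcal C$ is an algebra that contains $E$ and $f$ and is invariant under conjugation and under $\Delta$. By (N), it contains all polynomials in the real coordinates of an embedding of $\T^d$. These are dense in $C^1(\T^d)$, and so in $H^1$. Since $\varphi_1$ annihilates $\mathcal C$, it is zero.
\end{proof}

\subsection{The Gradient Estimate}

\begin{lemma}\label{DF}
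There are $\delta>0$, $\theta<1$ and $C_1$ such that, for bounded Lipschitz $\phi:Y_\delta\to\R$ and $n\ge1$,
\begin{equation}\label{df}
\Lip(P^n\phi)\le\theta^n\Lip\phi+C_1\osc\phi,
\end{equation}
all seminorms being taken on $Y_\delta$.
\end{lemma}

\begin{proof}
Let $J=D_uS(u,\eta)$, and let $\Pi$ project onto the frequencies $|\xi|\le N$. Operator norms and adjoints refer to $H^1$. By Lemma \ref{LY} we can fix $N$ and $\theta_0<1$ so that $\|J(1-\Pi)\|\le\theta_0$ on $\A\times\K$. Fix $\theta\in(\theta_0,1)$.

Enumerate the variables $\xi_{nl}$, and let $A_M:\R^M\to H^1$ be the derivative of $S$ in the first $M$ of them. Since $\|\partial_{\xi_{nl}}S\|_1\lesssim b_n\|h_n\|_{L^1}$, the operators $A_M$ converge to a Hilbert--Schmidt operator $A:\ell^2\to H^1$. For $\beta>0$ put
\[
R_{\beta,M}=\beta(\beta+A_MA_M^*)^{-1}.
\]
Let $u\in\A$. By Lemma \ref{Dense}, $A$ almost surely has dense range, and then $\beta(\beta+AA^*)^{-1}\to0$ strongly as $\beta\to0$. The operator $J\Pi$ has finite rank and $\|R_{\beta,M}\|\le1$. By dominated convergence we may choose $\beta$ and then $M$ so that
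\begin{equation}\label{resid}
\mathbb E\big(\|J(1-\Pi)\|+\|R_{\beta,M}J\Pi\|\big)<\theta.
\end{equation}
By Lemma \ref{GWP}, this persists on an open ball around $u$, with the same $\beta$ and $M$.

On that ball, given $\|w\|_1=1$, define $\zeta=A_M^*(\beta+A_MA_M^*)^{-1}J\Pi w\in\R^M$. Then
\[
Jw=A_M\zeta+r,\qquad r=J(1-\Pi)w+R_{\beta,M}J\Pi w.
\]
If $\phi\in C^1(H^1)$ is bounded and Lipschitz, it follows that
\[
D(P\phi)(u)w=\mathbb E\big[D\phi(S)\,r\big]+\mathbb E\big[\zeta\cdot\nabla_\xi(\phi\circ S-\inf\phi)\big].
\]
The first term is at most $\theta\Lip\phi$ in modulus, by \eqref{resid}. In the second, integrate by parts in the first $M$ variables. There are no boundary terms, $\varrho'\in L^1$, and $\zeta$ and its derivatives in these variables are bounded by Lemma \ref{GWP}. Thus $\|D(P\phi)\|\le\theta\Lip\phi+C\osc\phi$ on the ball.

Cover $\A$ by finitely many such balls. Choose $\delta$ so that each closed ball of radius $2\delta$ centered on $\A$ lies in one of them. For $u,v\in Y_\delta$ with $\|u-v\|_1\le\delta$, integration along the segment gives
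\[
|P\phi(u)-P\phi(v)|\le(\theta\Lip\phi+C\osc\phi)\|u-v\|_1.
\]
For the remaining pairs this is trivial once $C\ge1/\delta$.

A bounded Lipschitz function on $Y_\delta$ extends to $H^1$ with the same oscillation and Lipschitz constant. By \cite{LL}, the extension is a uniform limit of $C^1$ functions for which neither quantity is larger. This proves the case $n=1$ with the constant $C$. Since $\osc P\phi\le\osc\phi$ on $Y_\delta$, iteration gives \eqref{df} with $C_1=C/(1-\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The chain is Feller and preserves the compact set $\A$, so an ergodic stationary measure exists. By Lemma \ref{Comp}, every stationary measure is carried by $\A$.

For each ergodic measure $\mu$, choose a point $u_\mu\in\A$ whose averaged transition probabilities converge weakly to $\mu$. Averaging \eqref{df} in $n$ gives
\[
\Big|\int\phi\,d\mu-\int\phi\,d\mu'\Big|\le C_1\osc\phi\,\|u_\mu-u_{\mu'}\|_1.
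\]
Distinct ergodic measures are mutually singular, so $\|u_\mu-u_{\mu'}\|_1\ge1/C_1$ when $\mu\ne\mu'$. As $\A$ is compact, there are only finitely many.

Now let $g(\rho)=\rho^m$ and $\epsilon=(1-\theta)/(8C_1)$. By Theorem \ref{T2} there is $n_0\ge1$ such that the flow with $\eta=0$ carries $Y_\delta$ into the ball $B(u_*,\epsilon/2)$ at time $n_0$. The solution map is Lipschitz in $\eta$ on bounded sets, and $\|\eta\|_{L^\infty(0,n_0;E)}$ is smaller than any given number with positive probability. Hence there is $c_0>0$ such that
\[
\mathbb P\big(u(n_0)\in B(u_*,\epsilon)\big)\ge c_0\qquad\text{for all }u_0\in Y_\delta.
\]
Consequently, on $Y_\delta$,
\[
\osc(P^{n_0}\phi)\le(1-c_0)\osc\phi+2c_0\epsilon\Lip\phi.
\]
Put $\lambda=c_0/(2C_1)$ and add $\lambda$ times \eqref{df}. The result is
\[
\osc(P^{n_0}\phi)+\lambda\Lip(P^{n_0}\phi)\le\Big(1-\frac{c_0}2\Big)\osc\phi+\frac{1+\theta}2\,\lambda\Lip\phi.
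\]
Thus $\osc(P^n\phi)\le Ce^{-cn}(\osc\phi+\Lip\phi)$ on $Y_\delta$. For any stationary $\mu$, the number $\int\phi\,d\mu=\int P^n\phi\,d\mu$ lies between the infimum and the supremum of $P^n\phi$ on $Y_\delta$. This proves uniqueness and exponential convergence for data in $Y_\delta$. Every ball of $H^1$ enters $Y_\delta$ after a deterministic number of steps, which completes the proof.
\end{proof}

\end{document}
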